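\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\ccone}{\overline{\mathcal{C}}}
\newcommand{\Db}{\overline{D}}
\newcommand{\Wb}{\overline{W}}

\begin{document}
\title{Chromatic polynomials up to chordal factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a monic integer polynomial \emph{stably chromatic} if it becomes the chromatic polynomial of a graph after multiplication by the chromatic polynomial of some chordal graph. We prove two things:
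\begin{enumerate}
\item A monic integer polynomial is stably chromatic if and only if it has no zero in $(-\infty,0)\cup(0,1)\cup(1,32/27]$. This answers Wilf's question of which polynomials are chromatic, except for the multiplicities of the integer zeros. It follows that the characteristic polynomial of every central hyperplane arrangement is stably chromatic, and that every finite Galois extension of $\Q$ is the splitting field of a chromatic polynomial.
\item If graphs are replaced by subspace arrangements embedded in the braid arrangement, then every monic integer polynomial occurs.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}
In \cite{wilf}, Wilf asked which polynomials arise as the chromatic polynomial $P_G(q)$ of a graph $G$. One approach goes through commutative algebra. Steingr\'{\i}msson \cite{steingrimsson} encoded $P_G$ in the Hilbert series of the coloring complex of $G$. This complex is Cohen--Macaulay by Jonsson \cite{jonsson} and shellable by Hultman \cite{hultman}, who also extended the encoding to subspace arrangements of types $A$ and $B$. Hersh and Swartz \cite{HS} gave it a convex ear decomposition. These results yield inequalities which all chromatic polynomials satisfy, as does Huh's log-concavity theorem \cite{huh}.

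Another approach concerns the zeros. By a theorem of Jackson \cite{jackson}, no chromatic polynomial vanishes anywhere in
\[
\F=(-\infty,0)\cup(0,1)\cup\left(1,\tfrac{32}{27}\right].
\]
On the other hand, chromatic zeros are dense in $[32/27,\infty)$ by Thomassen \cite{thomassen} and in the complex plane by Sokal \cite{sokal}.

Less is known about constructing a graph from a given polynomial. Since $P_G$ vanishes at all nonnegative integers below the chromatic number, it is customary to disregard the factors $q-j$, $j\geq0$, and to ask what the remaining factor can be. Cameron and Morgan \cite{CM} realized every irreducible monic integer quadratic in this way after a suitable integer translation, and Bohn \cite{bohn} did the same for cubics.

This paper solves the problem in all degrees, with no translation. Say that a monic $f\in\Z[q]$ is \emph{stably chromatic} if
\[
P_G=f\cdot P_\Gamma
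\]
for some graph $G$ and some chordal graph $\Gamma$. Our main result, Theorem \ref{th:main}, is that \emph{$f$ is stably chromatic if and only if it has no zero in $\F$}. Thus one may prescribe all the non-integer zeros of a chromatic polynomial, with their multiplicities, and have no others. Jackson's theorem is the only restriction on them besides the obvious arithmetic one.

The proof has two parts. In Section \ref{se:positive} we realize every polynomial which has the correct sign on a certain set $X$, defined by means of graphs whose chromatic zeros are all integers. In Sections \ref{se:removal} and \ref{se:main} we show that $X$ ends at $32/27$. The main step is to embed a given two-terminal graph in a larger graph in such a way that all non-integer zeros disappear. Consequences for number fields and for arrangements are collected in Section \ref{se:consequences}.

Several tools are borrowed. Attaching vertices to a large clique is the device used in \cite{bohn,CM}. Effective weights of two-terminal graphs, and the diamond map which accounts for the number $32/27$, are treated in \cite{JS,sokal}. Section \ref{se:positive} is modeled on the positivity theorems of P\'olya \cite{polya} and Krivine \cite{krivine}. The next section contains background, and the basic constructions are in Section \ref{se:gadgets}.

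\section{Preliminaries}
\subsection{Chromatic polynomials}
Graphs are finite and simple. We write $(q)_n=q(q-1)\cdots(q-n+1)$.

\begin{theorem}[Jackson \cite{jackson}; see Theorem 1.1 in \cite{JS}]\label{th:jackson}
The polynomial $P_G$ has no zero in $\F$. If $G$ is $2$-connected, then $0$ and $1$ are simple zeros of $P_G$.
\end{theorem}

The chromatic polynomial of a chordal graph has the form $\prod_{j=0}^k(q-j)^{e_j}$ with all $e_j\geq1$. Every such product occurs: start with $K_{k+1}$, and for each further factor $q-j$ add a vertex adjacent to $j$ of the original ones. To prove that $f$ is stably chromatic, it is therefore enough to find a graph with
\begin{equation}\label{eq:enough}
P_G=f\cdot\prod_{j=0}^k(q-j)^{e_j},\qquad e_j\in\Z.
\end{equation}
Indeed, adding disjoint copies of $K_{k+1}$ makes all the exponents positive.

\subsection{A ring of rational functions}
A polynomial is \emph{split} if it is a product, possibly empty, of factors $q-j$ with integers $j\geq2$. Let $\Lambda$ be the ring of fractions $f/\Delta$ with $\Delta$ split, $f\in\Z[q]$ and $\deg f\leq\deg\Delta$. Dropping the degree condition gives the ring $\Lambda[q]$. Let $\Lambda_\Q$ be the $\Q$-span of $\Lambda$. Each $r\in\Lambda_\Q$ has a finite value $r(\infty)=r(-\infty)$ and is continuous on the compact interval $[-\infty,3/2]$.

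For integers $j\geq2$, put
\[
x_j=\frac1{j-q},\qquad z_j=1-x_j=\frac{q-j+1}{q-j},\qquad Z_j=z_2z_3\cdots z_j=\frac{q-1}{q-j}.
\]
Note that $1-Z_j=(j-1)x_j$.

For $b\geq3$, let $\Lambda_b$ be the group of elements of $\Lambda$ with no pole greater than $b$ and at most a simple pole at $b$. Expanding $f$ in the partial products of $\Delta$, we see that $f/\Delta\in\Lambda$ is an integer combination of reciprocals of monic divisors of $\Delta$. Hence $\Lambda_b$ is spanned over $\Z$ by the monomials $z_2^{e_2}\cdots z_b^{e_b}$ with all $e_j\geq0$ and $e_b\leq1$.

For fixed $r\in\Lambda_\Q$ and large $b$ we have
\begin{equation}\label{eq:far}
rx_b=r(b)x_b+\frac{r_b}{b},\qquad\text{where } r_b=b\,\frac{r-r(b)}{b-q}.
\end{equation}
The denominator of $r_b$ divides that of $r$. Thus the $r_b$ lie in a fixed finite-dimensional subspace of $\Lambda_\Q$, in which they converge to $r-r(\infty)$ as $b\to\infty$.

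We also need the one-variable case of P\'olya's theorem.

\begin{theorem}[P\'olya \cite{polya}]\label{th:polya}
If $\varphi\in\R[u]$ is positive on $[0,\infty)$, then $(1+u)^k\varphi$ has nonnegative coefficients for all large $k$.
\end{theorem}

\section{Gadgets and their weights}\label{se:gadgets}
A \emph{gadget of level $\ell$} is a graph $H$ with a distinguished clique $K$ of size $\ell$, the \emph{base}, and two further vertices $s,t$, the \emph{terminals}, which are adjacent to all of $K$. Color $K$ properly and give $s$ and $t$ colors not used on $K$. Let $D(q)$ be the number of extensions to a proper $q$-coloring of $H$ when the terminals have different colors, and $N(q)$ the number when they have the same color. If $s$ and $t$ are not adjacent, then
\[
D=\frac{P_{H+st}}{(q)_{\ell+2}}\qquad\text{and}\qquad N=\frac{P_{H/st}}{(q)_{\ell+1}}
\]
are monic integer polynomials of the same degree. We call $N/D$ the \emph{ratio} of $H$. An edge $st$ has ratio $0$. The level can be raised without changing $D$ or $N$, by adding vertices to the base.

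A \emph{weight} is the ratio of a gadget whose terminals are not adjacent and whose polynomial $D$ is split. Every weight $y$ lies in $\Lambda$ and has $y(\infty)=1$. The constant $1$ is a weight. So is $z_j$, as one sees from a single vertex adjacent to both terminals and to a base of size $j-2$. Gluing two gadgets along their bases and terminals shows that a product of weights is a weight. In particular, every element of $\Lambda$ is a sum of \emph{signed weights} $\pm y$.

Let $\Y$ be the semiring of finite sums of weights, and let $\T$ be the set of finite sums of elements $1-y$ with $y$ a weight. Empty sums are allowed. Write $\Y_\Q$ and $\T_\Q$ for the cones of their nonnegative rational multiples, and write $r\preceq r'$ if $r'-r\in\Y$. An element $Y\in\Y$ is a sum of exactly $Y(\infty)$ weights, so
\begin{equation}\label{eq:YT}
Y\in\Y\quad\Longrightarrow\quad Y(\infty)-Y\in\T.
\end{equation}
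A family of memberships in $\Y$ or $\T$ holds \emph{at bounded level} if all the weights involved come from gadgets of one common level. Taking sums and products preserves this property.

\begin{lemma}\label{le:unit}
Let $b\geq3$ and $r\in\Lambda_b$. For all large integers $n$ we have, at bounded level,
\[
\pm r\preceq nz_b\qquad\text{and}\qquad nx_b-r+r(\infty)\in\T.
\]
\end{lemma}
\begin{proof}
For $j\geq2$,
\begin{equation}\label{eq:two}
2z_{j+1}=1+z_jz_{j+1}.
\end{equation}
Suppose that a monomial $\mu$ in the $z_i$ contains $z_{j+1}$ and satisfies $\mu\preceq nz_b$. Then $\mu z_j\preceq2nz_b$ and $\mu/z_{j+1}\preceq2nz_b$. Starting from $z_b$, these two moves reach every monomial $z_2^{e_2}\cdots z_b^{e_b}$ with $e_b\leq1$. Such monomials span $\Lambda_b$, so $\pm r\preceq nz_b$ for some $n$. For larger $n$ we add copies of $z_b$. The second assertion follows from \eqref{eq:YT}.
\end{proof}

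The next construction adds weights.

\begin{lemma}\label{le:hub}
Let each of $y_1,\dots,y_n$ be either $0$ or a weight of level at most $\ell$. Put $t_i=1-y_i$ and $R=q-\ell-\sum_it_i$.
\begin{enumerate}
\item[(i)] There is a split polynomial $\Delta$ such that $(q)_{\ell+n}\Delta R$ is a chromatic polynomial.
\item[(ii)] If $n\geq 2$ and $R$ is a quotient of split polynomials, then $1+t_1t_2/R$ is a weight.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a clique $K\cup\{c_1,\dots,c_n\}$ with $|K|=\ell$, and a new vertex $h$ adjacent to $K$. For each $i$, attach a gadget of weight $y_i$ with base $K$ and terminals $h,c_i$, or the edge $hc_i$ if $y_i=0$. Let $\Delta$ be the product of the polynomials $D$ of these gadgets. Fix a proper coloring of the clique. It has $\Delta y_i$ extensions in which $h$ gets the color of $c_i$, and $\Delta$ extensions for each of the $q-\ell-n$ unused colors. The total is $\Delta R$, which proves (i).

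Now delete the edge $c_1c_2$. The result is a gadget with terminals $c_1,c_2$ and with $D=\Delta R$. If the terminals have the same color, then $y_1+y_2$ is replaced by $y_1y_2+1$ in the count. Thus $N=\Delta(R+t_1t_2)$, which proves (ii).
\end{proof}

\begin{example}
With $\ell=0$, four edges and one copy of $z_2$, we get $R=(q-3)^2/(q-2)$. The graph is $K_6$ with one edge subdivided. This is Read's example of a non-chordal graph whose chromatic zeros are all integers; see \cite{CM}.
\end{example}

Generalizing the example, we can multiply elements of $\T$ at the cost of some distant poles.

\begin{lemma}\label{le:product}
$\,$
\begin{enumerate}
\item[(i)] For all integers $a,n\geq3$, both $1-x_ax_n$ and $1-(2-q)x_ax_n$ are weights.
\item[(ii)] Suppose that each of $1-t_1$ and $1-t_2$ is $0$ or a weight. If $a$ is large, and $n$ is large in terms of $a$, then $1-t_1t_2z_ax_n$ is a weight.
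\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma \ref{le:hub}(ii) to
\[
R=\frac{(q-a)(q-n)}{q-b}=q-(a+n-b)-(a-b)(n-b)x_b,
\]
for which $-1/R=(b-q)x_ax_n$. For (i), take $b=2$ and $\ell=0$, use edges and copies of $z_2$, and let $(t_1,t_2)$ be $(1,x_2)$ or $(1,1)$.

For (ii), take $b=a-1$ so large that $t_1,t_2\in\Lambda_b$, and put $e=(t_1+t_2)(\infty)$. By Lemma \ref{le:unit}, the element $t=(n-b)x_b-t_1-t_2+e$ lies in $\T$ for large $n$, at bounded level. We have $R=q-\ell-t_1-t_2-t$ with $\ell=n+1-e$, and $\ell$ eventually exceeds all the levels.
\end{proof}

\begin{lemma}\label{le:uniform}
For every $r\in\Lambda_\Q$ there is a positive integer $C$ such that, for all large $b$,
\[
Cz_b-rx_b\in\Y_\Q\qquad\text{and hence}\qquad(C+r)x_b\in\T_\Q.
\]
\end{lemma}
\begin{proof}
Fix an integer $a\geq3$ greater than the poles of $r$. For $b>a$, Lemma \ref{le:product}(i) gives
\[
(b-2)z_b-(a-2)z_a=(b-a)\bigl(1-(2-q)x_ax_b\bigr)\in\Y,
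\]
so $z_a\preceq bz_b$. The functions $r_b$ of \eqref{eq:far} are bounded in a finite-dimensional space with a basis in $\Lambda_a$. By Lemma \ref{le:unit} there is a $c$, independent of $b$, with $cz_a-r_b\in\Y_\Q$. Therefore $cz_b-r_b/b\in\Y_\Q$. As for the other term in \eqref{eq:far}, the numbers $r(b)$ are bounded, and $\pm x_b\preceq3z_b$ since $1\preceq2z_b$ by \eqref{eq:two}.
\end{proof}

Define the compact set
\[
X=\{q\in[-\infty,3/2]\mid y(q)\leq1\text{ for every weight }y\}.
\]
Squares of weights are weights, so in fact $|y|\leq1$ on $X$.

\begin{lemma}\label{le:lower}
The set $X$ contains $[-\infty,32/27]$.
\end{lemma}
\begin{proof}
Suppose that a weight $y$ has $y(q_0)>1$ at a real point $q_0\leq32/27$. Fix $\ell\geq2$ at least as large as its level. For large $n$, the function $R=q-\ell-n(1-y)$ is positive at $q_0$ and nonzero at $0$ and $1$. It is negative near $-\infty$, so it has a zero in $\F$. By Lemma \ref{le:hub}(i), this contradicts Theorem \ref{th:jackson}.
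\end{proof}

\section{Functions which are positive on $X$}\label{se:positive}
Elements of $\T$ are nonnegative on $X$. In this section we prove a converse and use it to construct chromatic polynomials.

\begin{theorem}\label{th:positive}
If $p\in\Lambda_\Q$ is positive on $X$, then $px_b\in\T_\Q$ for all large $b$.
\end{theorem}
\begin{proof}
Let $\cone$ be the convex cone of all $p\in\Lambda_\Q$ which satisfy the conclusion. It contains $1$. By Lemma \ref{le:uniform},
\[
\|r\|=\inf\{C\in\Q_{>0}\mid C+r\in\cone\text{ and }C-r\in\cone\}
\]
is a finite seminorm on $\Lambda_\Q$. Let $\ccone$ be the cone of all $p$ such that $p+\varepsilon\in\cone$ for every rational $\varepsilon>0$. It is closed under limits in the seminorm. It suffices to show that every $p$ which is positive on $X$ belongs to $\ccone$, since we may then apply this to $p-\varepsilon$ for a small $\varepsilon$.

By Lemma \ref{le:product}(i), the cone $\cone$ contains $x_a$ and $(2-q)x_a=1-(a-2)x_a$ for $a\geq3$. Thus $\|x_a\|\leq1/(a-2)$. It follows from \eqref{eq:far} that $rx_b\to0$ for every $r$. If $r(\infty)=0$, then $br(b)$ is bounded, and it also follows that $brx_b\to r$. This gives two cancellation rules.
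\begin{enumerate}
\item[(a)] If $rz_b\in\ccone$ for all large $b$, then $r\in\ccone$.
\item[(b)] If $r(\infty)=0$ and $rx_b\in\ccone$ for all large $b$, then $r\in\ccone$.
\end{enumerate}

We first claim that $t_1\cdots t_k\in\ccone$ for all $t_1,\dots,t_k\in\T$. We may assume that each $1-t_i$ is a weight. If $k\leq2$, then Lemma \ref{le:product}(ii) gives $t_1\cdots t_kz_a\in\cone$ for large $a$, and (a) applies. If $k\geq3$, the same lemma and induction give $(t_1t_2z_ax_n)t_3\cdots t_k\in\ccone$. We cancel $x_n$ by (b) and then $z_a$ by (a).

More generally, $r=(2-q)^jt_1\cdots t_k$ lies in $\ccone$ whenever $j\geq0$ and $r$ vanishes at $\infty$. Indeed, for $j\geq1$ we have $rx_ax_n\in\ccone$ by induction on $j$, because $(2-q)x_ax_n\in\T$. Now use (b) twice.

Next, let $p$ be positive on all of $[-\infty,3/2]$. Write $p=fx_{j_1}\cdots x_{j_d}$, where $f\in\Q[q]$ has degree $d$ and is positive on $(-\infty,3/2]$. By Theorem \ref{th:polya} with $u=3-2q$, for some $k$ the function $p$ is a nonnegative rational combination of the functions
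\[
(3-2q)^ix_2^kx_{j_1}\cdots x_{j_d},\qquad0\leq i\leq k+d.
\]
These are finite at $\infty$. Since $3-2q=(2-q)^2(1-z_2^2)$, the previous paragraph shows that
\begin{equation}\label{eq:module}
pt\in\ccone\qquad\text{for all }t\in\T.
\end{equation}
Furthermore,
\[
p=p(\infty)(2-q)x_a+\bigl[(a-2)p+(2-q)(p-p(\infty))\bigr]x_a,
\]
and the bracket is positive on $[-\infty,3/2]$ for large $a$. Applying \eqref{eq:module} to the bracket, we get $p\in\ccone$.

Finally, suppose only that $p>0$ on $X$. By compactness there are $t_1,\dots,t_k\in\T$ such that, at each point of $[-\infty,3/2]$ where $p\leq0$, some $t_i$ is negative. For a large constant $C$, the continuous functions $p_i=C\max(-t_i,0)$ satisfy
\[
p-\sum_ip_it_i>0\qquad\text{on }[-\infty,3/2].
\]
The function $x_2$ maps this interval homeomorphically onto $[0,2]$. By the Weierstrass approximation theorem, we can keep the inequality while replacing each $p_i$ by an element of $\Q[x_2]$ which is positive on the interval. Then $p-\sum_i p_it_i$ and all the $p_it_i$ lie in $\ccone$. Hence so does $p$.
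\end{proof}

\begin{theorem}\label{th:realize}
Let $f\in\Z[q]$ be monic of degree $d$. If $p=f/(q-2)^d$ is positive on $X$, then $f$ is stably chromatic.
\end{theorem}
\begin{proof}
By Theorem \ref{th:positive} there are a rational $\varepsilon>0$ and an integer $b\geq3$ with $(p-\varepsilon)x_b\in\T_\Q$. For an integer $a>b$, put $g=p\,(q-a)/(q-b)$. Then
\[
g-1-x_b=(a-b)(p-\varepsilon)x_b+\bigl((a-b)\varepsilon-1\bigr)x_b+(p-1).
\]
By Lemma \ref{le:unit} we may fix $a$ so that this lies in $\T_\Q$. Choose an integer $M_0\geq1$ with $M_0(g-1-x_b)\in\T$, and put $e=q(g-1)\in\Lambda_b$. We have
\[
(q-M)g=q-\bigl(M-e(\infty)\bigr)-\bigl[M(g-1-x_b)+\bigl(Mx_b-e+e(\infty)\bigr)\bigr].
\]
For large multiples $M$ of $M_0$, the square bracket lies in $\T$ at bounded level. Lemma \ref{le:hub}(i), with $\ell=M-e(\infty)$, now gives a graph satisfying \eqref{eq:enough}.
\end{proof}

\section{Removing the non-integer zeros}\label{se:removal}
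To determine $X$ we need weights which exceed $1$ close to $32/27$. Series and parallel compositions supply ratios with this property, but their denominators are not split. Our goal here is to convert such ratios into weights.

The construction uses functions of unbounded degree, so we begin with a version of Lemma \ref{le:unit} which is uniform over all powers of an element.

\begin{lemma}\label{le:powers}
Let $\lambda$ be a positive integer, and let $\eta$ be a sum of fewer than $\lambda$ signed weights. There is a $w\in\Y$ such that $\pm\eta^k\preceq\lambda^kw$ for all $k\geq0$, at bounded level.
\end{lemma}
\begin{proof}
Let $Y$ be the sum of the same weights without signs, so that $\pm\eta^k\preceq Y^k$. By Lemma \ref{le:lower}, $\lambda-Y$ is positive on $[-\infty,1]$. Write it as $f/\Delta$ with $\Delta$ split of degree $d$, and take an integer $b\geq2$ greater than all real zeros of $f\Delta$. Then $f/(q-b)^d=\varphi(Z_b)$ for some $\varphi\in\Q[u]$. Since $Z_b$ maps $[-\infty,1]\cup(b,\infty)$ onto $[0,\infty)$, the polynomial $\varphi$ is positive on $[0,\infty)$.

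By Theorem \ref{th:polya} there are positive integers $c,n$ such that $c(1+u)^n\varphi$ has nonnegative integer coefficients. Its constant term is positive. The element
\[
w_0=c(1+Z_b)^n\frac{\Delta}{(q-b)^d}
\]
lies in $\Y$, because $(q-j)/(q-b)=z_{j+1}\cdots z_b$. By construction $1\preceq(\lambda-Y)w_0$. Hence $Yw_0\preceq\lambda w_0$ and $1\preceq\lambda w_0$, so that
\[
Y^k\preceq\lambda Y^kw_0\preceq\lambda^{k+1}w_0.
\]
Take $w=\lambda w_0$.
\end{proof}

For the rest of this section, $H$ is a gadget of level $0$ with non-adjacent terminals and polynomials $D,N$ of degree $d$. Put
\[
W=N-D,\qquad\Db=\frac{D}{(q-2)^d},\qquad\Wb=\frac{W}{(q-2)^d}.
\]
Thus $\Db(\infty)=1$ and $\Wb(\infty)=0$. Congruences are taken modulo $\Db$ in $\Lambda[q]$. If $r\in\Lambda$ and $r\equiv0$, then $r/\Db\in\Lambda$. The element $\kappa=q-(q-2)\Db$ of $\Lambda$ satisfies $\kappa\equiv q$, so every residue class meets $\Lambda$.

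\begin{lemma}\label{le:digits}
Suppose that $\Db>0$ on $X$. There are integers $B>\lambda\geq1$ and elements $\eta_1,\eta_B\in\Lambda$, vanishing at $\infty$, such that
\[
\eta_1\equiv1,\qquad\eta_B\equiv B,
\]
and each of $\eta_1$, $\eta_B$, $B\eta_1$, $B\eta_B$ is a sum of fewer than $\lambda$ signed weights.
\end{lemma}
\begin{proof}
Let $\beta$ run over the complex zeros of $D$ outside $\{2,3,\dots\}$, with multiplicity. We first find a weight $y$ with $|y(\beta)|>1$ for all $\beta$. For a large integer $C$, the function $C\Db-1$ is positive on $X$ and equals $-1$ at each $\beta$. Theorem \ref{th:positive} therefore gives weights $1-t_1,\dots,1-t_k$ such that $t=\sum_i t_i$ has negative real part at each $\beta$. The same is true of $tz_a$ for large $a$. By Lemma \ref{le:product}(ii), we can fix such an $a$ for which
\[
y=\prod_i(1-t_iz_ax_n)
\]
is a weight for all large $n$. As $y(\beta)=1-t(\beta)z_a(\beta)/n+O(n^{-2})$, any sufficiently large $n$ will do.

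The polynomial $\prod_\beta(1-u/y(\beta))\in\Q[u]$ has no zero in the closed unit disc. Multiply it by a long partial sum of the Taylor series of its reciprocal, and clear denominators. We obtain $\chi=\sum_i\chi_iu^i\in\Z[u]$ with $\chi_0>\sum_{i\geq1}|\chi_i|$. The function $\chi(y)$ vanishes at each $\beta$ to at least the same order as the monic polynomial $D$, so $\chi(y)\equiv0$. Fix $\rho>1$ with $\chi_0>\sum_{i\geq1}|\chi_i|\rho^i$.

Given an integer $m\geq1$, choose a polynomial $F_m=\sum_ic_iu^i\in\Z[u]$ with $F_m(y)\equiv m$ for which $\sum_i|c_i|\rho^i$ is least. Comparison with the constant polynomial $m$ shows that the minimum exists, and that $c_i=0$ whenever $\rho^i>m$. Moreover $|c_i|<\chi_0$ for all $i$, since otherwise adding one of $\pm u^i\chi$ would decrease the sum. Hence $F_m(y)$ is a sum of $O(1+\log m)$ signed weights.

For $m\in\{1,B\}$, put
\[
\eta_m=x_{B+1}\bigl(F_{m(B+1)}(y)-\kappa F_m(y)\bigr)\equiv x_{B+1}\,m(B+1-q)=m.
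\]
Both $x_{B+1}=1-z_{B+1}$ and $Bx_{B+1}=1-Z_{B+1}$ are sums of two signed weights. Thus $\eta_m$ and $B\eta_m$ are sums of $O(\log B)$ signed weights, and it remains to take $B$ large.
\end{proof}

Call $H$ \emph{unimodular} if $D$ and $W$ generate the unit ideal of $\Lambda[q]$.

\begin{theorem}\label{th:removal}
Suppose that $H$ is unimodular and that $\Db>0$ on $X$. Then there are integers $a,b,m,M\geq2$ such that
\[
1+\frac{(q-b)\Wb}{(q-a)(q-m)(q-M)}
\]
is a weight. Consequently, $N/D\leq1$ on $X$.
\end{theorem}
\begin{proof}
The last assertion follows from the first, which forces $\Wb\leq0$ on $X$.

We shall attach both terminals of $H$ to a large clique. Up to a split factor, the number of extensions of a coloring of the clique will have the form $D(q-m)R+WS$. In Steps 1--3 we find functions $R$ and $S$ which make this expression a quotient of split polynomials and which can be assembled from weights. The graph is built in Step 4.

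\medskip\noindent\emph{Step 1: Approximating $1/\Db$.}
Take $B,\lambda,\eta_1,\eta_B$ from Lemma \ref{le:digits}. By Lemma \ref{le:powers} there is a single $w\in\Y$ such that, at bounded level,
\begin{equation}\label{eq:powers}
\pm\eta^k\preceq\lambda^kw\qquad\text{for }k\geq0\text{ and }\eta\in\{\eta_1,\eta_B,B\eta_1,B\eta_B\}.
\end{equation}
Choose $\gamma\in\Lambda$ with $\gamma\Wb\equiv1$, and define
\[
A_k=\frac{B^k-\gamma\Wb\eta_B^k}{\Db}\in\Lambda.
\]
Then $A_k(\infty)=B^k$. Since $|\eta_B|<\lambda<B$ on $X$, the functions $A_k/B^k$ tend to $1/\Db$ uniformly on $X$.

We have $A_{k+1}-BA_k=h\eta_B^k$, where $h=\gamma\Wb(B-\eta_B)/\Db\in\Lambda$. Writing $h$ as a sum of signed weights and using \eqref{eq:powers}, we find $\omega\in\Y$ with $\pm h\eta_B^k\preceq\lambda^k\omega$ for all $k$. Summation gives, at bounded level,
\begin{equation}\label{eq:tail}
\pm\bigl(A_L-B^{L-j}A_j\bigr)\preceq B^{L-j}\lambda^j\omega\qquad\text{for }L\geq j.
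\end{equation}

Fix a positive integer $c$ with $c+1>\Db$ on $X$, and put
\[
V_0=(c+1)\frac{\lambda^j\omega+A_j}{B^j},\qquad V_1=c\,\frac{\lambda^j\omega-A_j}{B^j},\qquad v=(V_0+V_1)(\infty).
\]
As $j\to\infty$, the function $p=V_0-v$ tends to $(c+1)/\Db-1$ uniformly on $X$. Fix $j$ so that $p>0$ on $X$. Then fix a positive integer $\nu$ such that $\nu p\in\Lambda$ and $\nu p>2$ on $X$.

\medskip\noindent\emph{Step 2: The choice of $a$ and $b$.}
Let $b\geq3$ exceed the real zeros of $D$ and the poles of $w,\omega,\gamma,\kappa,\eta_1,\eta_B$ and $p$. Put $a=b+c(b-1)$ and
\[
U=\frac{q-a}{q-b}=c+1-cZ_b,\qquad V=V_0+Z_bV_1,\qquad g=1+(\nu p-1)x_b.
\]
By \eqref{eq:tail}, we have at bounded level
\begin{equation}\label{eq:V}
B^LV-UA_L\in\Y\qquad\text{for }L\geq j.
\end{equation}
The function $r=(1-q)(V_0+V_1-v)\in\Lambda_\Q$ does not depend on $b$, and $V=v+(b-1)px_b+rx_b$. Therefore
\[
\frac{b-1}{\nu}\,g-V-z_b=\Bigl(\frac{b-1}{\nu}-1\Bigr)z_b-v-rx_b.
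\]
For large $b$ this lies in $\Y_\Q$, by Lemma \ref{le:uniform} and the relation $1\preceq2z_b$. Also, $g-1-x_b=(\nu p-2)x_b$ lies in $\T_\Q$ for large $b$, by Theorem \ref{th:positive}. Fix such a $b$. Clearing denominators, we find positive integers $M_0$ and $m_0=M_0(b-1)/\nu$ with
\begin{equation}\label{eq:bulk}
m_0g-M_0V-M_0z_b\in\Y\qquad\text{and}\qquad m_0(g-1-x_b)\in\T.
\end{equation}

\medskip\noindent\emph{Step 3: The functions $R$ and $S$.}
From now on only $L$ varies, and it tends to infinity. Put $m=m_0B^L$ and $M=M_0B^L$. Call a sequence $r_L\in\Lambda$ \emph{negligible} if $\pm r_L\preceq n_Lz_b$ at bounded level, for some integers $n_L=o(B^L)$. In that case $r_L(\infty)=o(B^L)$.

Constant sequences in $\Lambda_b$ are negligible by Lemma \ref{le:unit}. Now let $e\in\Lambda_b$, and let $\eta$ be as in \eqref{eq:powers}. Write $e$ as a sum of signed weights $\pm\mu$ with $\mu\in\Lambda_b$, and apply Lemma \ref{le:unit} to each $\mu w\in\Lambda_b$. This gives $\pm e\eta^k\preceq C\lambda^kz_b$ with $C$ independent of $k$. Hence
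\begin{equation}\label{eq:negligible}
e\eta^L,\qquad e\eta^{L-1}\qquad\text{and}\qquad e\sum_{k<L}\eta^k\qquad\text{are negligible.}
\end{equation}

Define
\begin{gather*}
\xi=(\gamma\kappa U-g)\eta_1^L-M_0\gamma U\eta_B^L,\\
S=(q-m)(g+\xi),\qquad R=\frac{(q-M)U-\Wb(g+\xi)}{\Db},
\end{gather*}
so that
\begin{equation}\label{eq:total}
D(q-m)R+WS=(q-2)^d(q-m)(q-M)U.
\end{equation}
By \eqref{eq:negligible}, both $q\xi$ and $m\xi$ are negligible. For the first we use that $q\eta_1,q\eta_B\in\Lambda$, and for the second that $m\eta^L=m_0(B\eta)^L$. Thus
\[
S=q-mg-E_L,\qquad\text{where } E_L=-q(g-1)-(q-m)\xi\text{ is negligible.}
\]
For $L\geq2$, the value $E_L(\infty)=\nu p(\infty)-1$ is a positive integer. Expanding the definition of $R$ gives
\[
R=U\,\frac{q-\gamma\kappa\Wb}{\Db}-\Wb(\gamma\kappa U-g)\frac{\eta_1-1}{\Db}\sum_{k<L}\eta_1^k-M_0UA_L.
\]
The first term is $q$ plus a fixed element of $\Lambda_b$, and the second is negligible by \eqref{eq:negligible}. So $R-S-1=mg-M_0UA_L+E'_L$ with $E'_L$ negligible. We now have
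\begin{align*}
R-S-1&=B^L(m_0g-M_0V-M_0z_b)+M_0(B^LV-UA_L)+(Mz_b+E'_L),\\
q-m-S&=E_L(\infty)+m(g-1-x_b)+\bigl(mx_b+E_L-E_L(\infty)\bigr).
\end{align*}
By \eqref{eq:V}, \eqref{eq:bulk} and \eqref{eq:YT}, the following hold for large $L$, at bounded level:
\begin{enumerate}
\item[(A)] $R-S$ is $1$ plus an element of $\Y$;
\item[(B)] $q-m-S$ is a positive integer plus an element of $\T$.
\end{enumerate}
The number of weights in (A), including the initial $1$, is $(R-S)(\infty)=m-M+o(B^L)$. Fix $L$ so large that $m-(R-S)(\infty)$ exceeds all the levels.

\medskip\noindent\emph{Step 4: The graph.}
By (A) and (B) we can write
\[
R-S=\sum_{i\in I}y_i\qquad\text{and}\qquad q-m-S=\sum_{i\in J}(1-y_i),
\]
where $I$ and $J$ are disjoint, $|I|=m$, and each $y_i$ is $0$ or a weight. There are $i_1\in I$ with $y_{i_1}=1$ and $i_2\in J$ with $y_{i_2}=0$.

Take a clique with vertices $c_i$, $i\in I\cup J$, and a disjoint copy of $H$ with terminals $s,t$. Join $t$ to $c_i$ for all $i\in I$. Join $s$ to $c_i$ whenever $y_i=0$. For every other $i\neq i_1$, attach a gadget of weight $y_i$ with terminals $s,c_i$ and with base $\{c_k\mid k\in I,\ y_k=0\}$. This base is large enough by the choice of $L$. Let $\Delta$ be the product of the split polynomials of the attached gadgets. Finally, delete the edge $c_{i_1}c_{i_2}$. We regard the result as a gadget with terminals $c_{i_1},c_{i_2}$, whose base is the rest of the clique.

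Fix a proper coloring of the vertices $c_i$. For a color $\alpha$, let $\phi(\alpha)$ be the product of the $y_i$ over all $c_i$ of that color. Let $\psi(\alpha)$ be $0$ if some $c_i$ with $i\in I$ has color $\alpha$, and $1$ otherwise. Summing over the colors of $s$ and $t$, we find that the number of extensions is
\[
\Delta\Bigl(D\sum_\alpha\phi(\alpha)\sum_\alpha\psi(\alpha)+W\sum_\alpha\phi(\alpha)\psi(\alpha)\Bigr).
\]
If $c_{i_1}$ and $c_{i_2}$ have different colors, the three sums are $R$, $q-m$ and $S$. By \eqref{eq:total}, the count is then a quotient of split polynomials. Being a polynomial, it is split. If they have the same color, two values $(1,0)$ and $(0,1)$ of $(\phi,\psi)$ are replaced by $(0,0)$ and $(1,1)$. The first two sums are unchanged, and the third increases by $1$. The gadget thus has weight $1+\Wb/\bigl((q-m)(q-M)U\bigr)$, as required.
\end{proof}

\section{The stably chromatic polynomials}\label{se:main}
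We need a supply of unimodular gadgets. For $m\geq2$, let $H_m$ be the gadget of level $0$ obtained from $K_{m+1}$ by deleting an edge $st$. It has $D=(q-2)\cdots(q-m)$ and ratio $Z_m$. Call a gadget \emph{uniform} if it is obtained from some $H_m$ by repeatedly connecting several \emph{identical} copies in parallel or in series.

For $k$ copies in parallel, $(D,N)$ becomes $(D^k,N^k)$. For $k$ copies in series, $(W,qD+W)$ becomes $(W^k,(qD+W)^k)$, since these are the eigenvalues of the $q\times q$ matrix with $N$ on the diagonal and $D$ elsewhere. In particular, two copies of ratio $y$ in series have ratio
\[
\frac{y^2+q-1}{2y+q-2}.
\]

Let $X_1=X\cap[32/27,3/2]$.

\begin{lemma}\label{le:bounded}
If the ratio $y$ of a uniform gadget has no pole in $X_1$, then $|y|\leq1$ on $X_1$.
\end{lemma}
\begin{proof}
Let $H$ be any uniform gadget. Since $H+st$ is $2$-connected, Theorem \ref{th:jackson} shows that $D$ has no zero in $(-\infty,32/27]$.

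To see that $H$ is unimodular, consider a homomorphism from $\Lambda[q]$ to a field. We must show that $D$ and $W$ do not both map to $0$. If the image of $q$ is nonzero, this is true for $H_m$ and is preserved by the two rules above. If the image of $q$ is zero, then every integer $j\geq2$ is invertible in the field. The characteristic is then $0$, and $D$ maps to $D(0)\neq0$.

It follows that every zero of $D$ in $X_1$ is a pole of the ratio. Under the hypothesis of the lemma, $D$ therefore has no zero in $X$. Now apply Theorem \ref{th:removal} to two copies of $H$ in parallel, which gives $y^2\leq1$ on $X$.
\end{proof}

\begin{theorem}\label{th:X}
We have $X=[-\infty,32/27]$.
\end{theorem}
\begin{proof}
In view of Lemma \ref{le:lower}, we suppose that $X_1$ has a point greater than $32/27$ and derive a contradiction. Doubling in series and then in parallel acts on ratios by the diamond map of \cite{JS},
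\[
\Phi(y)=\left(\frac{y^2+q-1}{2y+q-2}\right)^2.
\]
For fixed $q\in X_1$, it is positive and strictly increasing on $[0,1-q/2)$, and it tends to infinity at the right endpoint. A fixed point $\tau^2$ in this interval, with $\tau>0$, satisfies $\tau^4+q-1=\tau(2-q-2\tau^2)$. That is,
\[
q=(1-\tau)(1+\tau)^2\leq\tfrac{32}{27}.
\]
For $q>32/27$ the increasing orbit of $0$ must therefore leave the interval. Let $k\geq1$ be least such that $\Phi^k(0)\geq1-q/2$ at some point $q_0\in X_1$.

On $X_1$, the functions $Z_m^2$ decrease strictly and uniformly to $0$. By compactness, if $m$ is large then $0<\Phi^i(Z_m^2)<1-q/2$ on $X_1$ for all $i<k$. Thus $\Phi^k(Z_m^2)$ has no pole in $X_1$, and Lemma \ref{le:bounded} gives
\[
\Phi^k(0)<\Phi^k(Z_{m+1}^2)<\Phi^k(Z_m^2)\leq1\qquad\text{on }X_1.
\]
So $y=\Phi^k(Z_{m+1}^2)$ is the ratio of a uniform gadget, with $0<y<1$ on $X_1$ and $y(q_0)>1-q_0/2$. Consequently $\sigma=(1-y)/(y+q-1)$ is positive on $X_1$, and $\sigma(q_0)<1$.

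For odd $n$, connecting $n$ copies in series gives the ratio
\[
y_n=\frac{1-(q-1)\sigma^n}{1+\sigma^n}.
\]
We have $|y_n|<1$ on $X_1$, and $y_n(q_0)\to1$. Let $e$ be the least positive integer such that $\tilde y=y_n^{2e}$ is smaller than $1-q/2$ throughout $X_1$. Then $e\to\infty$ with $n$. By minimality, $y_n^{2e-2}\geq1-q/2\geq1/4$ at some point $q_1\in X_1$. At that point,
\[
0<1-q_1/2-\tilde y(q_1)\leq1-4^{-1/(e-1)}.
\]
The function $(\tilde y^2+q-1)/(2\tilde y+q-2)$ is the ratio of a uniform gadget and has no pole in $X_1$. At $q_1$ its numerator is at least $5/27$, while its denominator tends to $0$ as $n\to\infty$. This contradicts Lemma \ref{le:bounded}.
\end{proof}

The main result now follows.

\begin{theorem}\label{th:main}
A monic polynomial $f\in\Z[q]$ satisfies $P_G=f\cdot P_\Gamma$ for some graph $G$ and some chordal graph $\Gamma$ if and only if $f$ has no zero in $(-\infty,0)\cup(0,1)\cup(1,32/27]$.
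\end{theorem}
\begin{proof}
Necessity is Theorem \ref{th:jackson}. For sufficiency, \eqref{eq:enough} allows us to remove all factors $q$ and $q-1$ from $f$. Then $f/(q-2)^{\deg f}$ is positive on $[-\infty,32/27]$, and Theorems \ref{th:X} and \ref{th:realize} apply.
\end{proof}

\section{Number fields and arrangements}\label{se:consequences}
In terms of zeros, Theorem \ref{th:main} reads as follows.

\begin{corollary}\label{co:zeros}
A finite multiset of complex numbers, none of them in $\Z$, is the multiset of all non-integer zeros of some chromatic polynomial if and only if it consists of algebraic integers, is invariant under Galois conjugation, and avoids $(-\infty,32/27]$.
\end{corollary}

For instance, there is a graph whose only non-integer chromatic zeros are $\pm\sqrt{-1}$. For an arbitrary monic $f\in\Z[q]$, the translate $f(q-n)$ is stably chromatic for all large $n$. Applying this to the minimal polynomial of an integral primitive element, we obtain the next statement.

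\begin{corollary}
Every finite Galois extension of $\Q$ is the splitting field of the chromatic polynomial of a graph. Hence the Galois groups of chromatic polynomials are exactly the finite groups which occur as Galois groups over $\Q$.
\end{corollary}

Two conjectures of Cameron and Morgan \cite{CM} about individual zeros are special cases of Corollary \ref{co:zeros}. If $\alpha$ is an algebraic integer, then $\alpha+n$ is a chromatic zero for all large integers $n$. If $\alpha$ is a chromatic zero, then so is $n\alpha$ for every integer $n\geq1$, since either $\alpha$ is a nonnegative integer or all its real conjugates exceed $32/27$.

Edwards, Hierons and Jackson \cite{EHJ} proved that the characteristic polynomial of a loopless matroid has no zero in $\F$. This gives:

\begin{corollary}\label{co:matroid}
The characteristic polynomial of every loopless matroid, and hence of every central hyperplane arrangement, is stably chromatic.
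\end{corollary}

Hersh and Swartz \cite{HS} found matroids which violate the inequalities that the coloring complex imposes on chromatic polynomials. By Corollary \ref{co:matroid}, every such violation can be repaired by inserting factors $q-j$.

We end with subspace arrangements. Recall that a coloring of a hypergraph is proper if no edge is monochromatic. A hypergraph $G$ without inclusions among its edges determines a subspace arrangement embedded in the braid arrangement, whose characteristic polynomial is $P_G(q)/q$; see \cite[Section 5]{hultman}. Allowing subspaces of codimension two already removes the restriction in Theorem \ref{th:main}.

\begin{theorem}\label{th:hyper}
For every monic $f\in\Z[q]$ there are a chordal graph $\Gamma$ and a hypergraph $G$, with edges of sizes two and three and no inclusions among them, such that $P_G=f\cdot P_\Gamma$.
\end{theorem}
\begin{proof}
Admit one more gadget, together with its products with the previous ones. It has a base of size three and a single further vertex, which is adjacent to the base and forms an edge of size three with the two terminals. Its weight is $(q-4)/(q-3)=1+x_3$. Lemma \ref{le:hub}(i) remains valid, and its construction creates no inclusions among edges. Now $-x_3\in\T$, so by Lemma \ref{le:unit} the set $\T$ contains every element of $\Lambda_3$ which vanishes at $\infty$. Put $p=f/(q-2)^{\deg f}$ and $e=q(p-1)$. Then
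\[
(q-M)p=q-\bigl(M-e(\infty)\bigr)-\bigl[M(p-1)+\bigl(e(\infty)-e\bigr)\bigr],
\]
and the square bracket lies in $\T$ at bounded level. For large $M$, Lemma \ref{le:hub}(i) gives \eqref{eq:enough}.
\end{proof}

By \cite[Section 5]{hultman}, $P_G(m+1)$ is the Hilbert polynomial of a monomial ideal attached to the link complex of the arrangement of $G$. Theorems \ref{th:main} and \ref{th:hyper} thus determine which multisets of non-integer zeros these Hilbert polynomials can have, both for hyperplane arrangements and for general subspace arrangements embedded in the braid arrangement.

\end{document}
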